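# The Δ+2 conjectures for neighbour-distinguishing edge colourings hold for large maximum degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every graph with sufficiently large maximum degree $\Delta$ and no isolated edge has a proper edge colouring with colours $1,\dots,\Delta+2$ in which adjacent vertices have different sums of incident colours. This proves, for large $\Delta$, the conjecture of Flandrin, Marczyk, Przybyło, Saclé and Woźniak, and hence also the conjecture of Zhang, Liu and Wang. The previous general bounds for these two problems were $\Delta+O(\sqrt\Delta)$ and $\Delta+19$.

## 1. Introduction

Let $G$ be a finite simple graph with maximum degree $\Delta$ and no isolated edge. Let $\chi'_\Sigma(G)$ be the least $n$ such that $G$ has a proper edge colouring from $[n]=\{1,\dots,n\}$ in which adjacent vertices have different *sums* of incident colours. Requiring only different *sets* of incident colours defines $\chi'_a(G)$, so $\chi'_a(G)\le\chi'_\Sigma(G)$.

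Zhang, Liu and Wang [17] conjectured that $\chi'_a(G)\le\Delta+2$ whenever $\Delta\ge3$. Flandrin et al. [4] conjectured the same for $\chi'_\Sigma$. The best general bounds, both for large $\Delta$, have been:

- $\chi'_a(G)\le\Delta+19$, due to Joret and Lochet [10], improving Hatami's $\Delta+300$ [8];
- $\chi'_\Sigma(G)\le\Delta+95\sqrt\Delta$, due to Przybyło [13].

Even $\chi'_\Sigma(G)\le\Delta+O(1)$ is stated as an open problem in [10]. Sharp bounds were known for special classes of graphs; see for example [1, 6].

**Theorem 1.** *There is $\Delta_0$ such that every graph $G$ with maximum degree $\Delta\ge\Delta_0$ and no isolated edge satisfies*
$$\chi'_a(G)\le\chi'_\Sigma(G)\le\Delta+2.$$

The bound is sharp for both parameters and every such $\Delta$. In a proper $(\Delta+1)$-edge-colouring of $K_{\Delta,\Delta}$, each vertex misses one colour, and a colour missed on one side is also missed on the other. We do not compute $\Delta_0$, and we do not settle the conjectures for small $\Delta$.

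**Outline.** We start with $\Delta+1$ colours. A Kempe change alters the missing colours at no more than two vertices, however long its chain is. We use this to apply the Local Lemma to many simultaneous Kempe changes. Repeating this along a card-shuffling network makes the missing colours look random in every neighbourhood. A nibble then finds a matching whose recolouring with colour $\Delta+2$ separates the vertices of nearly maximum degree.

Vertices of smaller degree are handled by a maximal matching $F$ among them, which is coloured last. Colouring an edge cannot separate its own ends, so we separate them beforehand, usually modulo 17.

Recolouring a sparse subgraph and contracting low-degree edges appear in [8, 10], and a final greedy step appears in [13]. The nibble is due to Rödl [14]; see [11] for equalizing coin flips. Cutting long alternating paths is familiar from distributed edge colouring [16]. Kempe changes are used to coordinate missing colours, for a different problem, in [5].

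## 2. Tools

Asymptotic notation refers to $\Delta\to\infty$, and implicit constants are absolute. We use the symmetric Local Lemma [11] and the following results.

**Read-$r$ Chernoff bound** [3, 7]. Let $Y=\sum Y_i$, where the $Y_i\in[0,M]$ are functions of independent random variables, each of which affects at most $r$ of the $Y_i$. We call $Y$ a *read-$r$ sum*. Then
$$\Pr(|Y-\mathbb EY|\ge x)\le2\exp\Big(-\frac{x^2}{rM(2\mathbb EY+x)}\Big).$$
This follows from the usual Chernoff argument and Finner's inequality $\mathbb E\prod e^{\lambda Y_i}\le\prod(\mathbb Ee^{r\lambda Y_i})^{1/r}$.

**Haxell's theorem** [9]. In a graph of maximum degree at most $d$, disjoint nonempty vertex sets of size at least $2d$ have an independent transversal.

**Vizing's theorem and fan lemma** [15, Chapter 2]. A multigraph of maximum degree $d$ and maximum multiplicity $p$ is $(d+p)$-edge-colourable. Also, let a multigraph have maximum degree at most $k$ and become $k$-edge-colourable on deleting one edge at $x$. If $d(y)+\operatorname{mult}(x,y)\le k$ for every neighbour $y$ of $x$, then it is $k$-edge-colourable.

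**Erdős–Littlewood–Offord** [2]. If $x_1,\dots,x_j\ge x>0$, the sum of a uniformly random subfamily lies in a given interval of length $x$ with probability $O(j^{-1/2})$.

**Morris's theorem** [12]. For even $n$, the Thorp shuffle of $n$ cards has total variation mixing time $O(\log^4n)$.

A *network* on a set is a sequence of matchings on that set. Their edges are called *swaps*. To *run* the network, go through the matchings in order and perform each swap independently with probability $1/2$.

**Lemma 2.** *For large $n$, there is a network of length $O(\log^5n)$ on $[n]$ whose output permutation is within total variation distance $n^{-20}$ of uniform.*

*Proof.* A Thorp step consists of independent fair swaps on a perfect matching, followed by a fixed permutation. The fixed permutations can be moved to the end by conjugation and discarded. For even $n$, Morris's theorem therefore gives error $n^{-C}$ for any fixed $C$.

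For odd $n$, alternately shuffle all positions but the last and all positions but the first. If these shuffles were exactly uniform, the arrangement would be uniform conditional on the omitted card. That card performs simple random walk on $K_n$, so 25 alternations suffice. ∎

## 3. Set-up

Put
$$k=\Delta+1,\qquad L=\log^{20}\Delta,\qquad \mu=\lceil\Delta^{0.9}/20\rceil,$$
$$m=\lceil e^{\sqrt{\log\Delta}}\rceil,\qquad q=34m^2,\qquad J=\lceil3\log_2q\rceil,\qquad \ell=17\cdot2^J.$$
Thus $L=m^{o(1)}$, while $m,q,\ell$ are all $\Delta^{o(1)}$.

### Colours

Starting from 1, divide $[k]$ into *blocks* of $\ell$ consecutive colours and a remainder of fewer than $\ell$ colours. Greedily choose $2m$ blocks whose indices form a Sidon set, with $m$ blocks inside $[1,\sqrt k]$ and $m$ inside $[k-\sqrt k,k]$.

Let $Z$ be the union of the chosen blocks and the remainder. Let $Q\subset Z$ consist of the first $17m$ colours of each chosen block. Then $|Q|=q$. The low and high halves of $Q$ each contain $q/34$ colours of every residue modulo 17. By the Sidon property,
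$$\text{every integer has }O(m)\text{ representations }a+c\text{ with }a\in Z,\ c\in Q.\tag{1}$$

For $i\in\mathbb Z_{17}$, let $C_i$ consist of the colours in $[k]\setminus Z$ congruent to $i$. These classes have the same even size $(1-o(1))k/17$. Set
$$A_i=C_i\cup C_{-i}\quad(1\le i\le8),\qquad A=A_1\cup\dots\cup A_4,\qquad B=A_5\cup\dots\cup A_8.$$

Let $X_0=Z\cup C_0$. Choose $X_0\subset X_1\subset X_2\subset[k]$ with $|X_i|=2|X_{i-1}|$, so that $|X_2|<k/4$. For $i=1,2$, fix a perfect matching $\tau_i$ between $X_{i-1}$ and $X_i\setminus X_{i-1}$. Each component of $\tau_1\cup\tau_2$ has four colours. Let $Z^+$ be the union of the components meeting $Z$. Then $|Z^+|=\Delta^{o(1)}$.

**Lemma 3.** *Let $R$ be a uniformly random subset of $C_i$ of a given size, and suppose $j=\min(|R|,|C_i\setminus R|)\ge1$. The sum of $R$ lies in a given interval of length $k$ with probability $O(j^{-1/2})$.*

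*Proof.* By complementation assume $|R|=j$. Write $|C_i|=2n$, and match the $h$-th smallest element to the $(h+n)$-th. Matched elements differ by at least $k/3$.

The number of matching edges inside $R$ has mean at most $j/4$. Its variance is also at most $j/4$, since the corresponding indicators are negatively correlated. So with probability $1-O(1/j)$, at least $j/3$ matching edges have exactly one element in $R$. Condition on the size of the intersection of $R$ with each matching edge, and apply Erdős–Littlewood–Offord. ∎

### Vertices

Degrees, neighbours and distances refer to $G$ unless stated otherwise. Put $h(v)=k-d(v)\ge1$.

Let $F$ be a maximal matching in the subgraph induced by the vertices with $h(v)\ge\Delta^{0.9}$. Let
$$U=\{v\notin V(F):h(v)\le\Delta^{0.96}\}.$$
Call $v$ *wide* if $\min(d(v),h(v))\ge\Delta^{0.75}$.

Until Section 9, a colouring means a proper edge colouring of $G'=G-F$ from $[k+1]$. Write $d'$ for degrees in $G'$, $c(e)$ for the colour of $e$, and $s(v)$ for the sum of the colours at $v$. Let $H_v$ be the set of colours in $[k]$ missing at $v$; these are its *holes*. Put $S_{uv}=H_u\triangle H_v$, abbreviated to $S$ when $uv$ is clear.

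Call $uv\in F$ *light* if $d'(u)+d'(v)\le0.9k$, and *heavy* otherwise.

**Lemma 4.** *There is a colouring from $[k]$ in which every $uv\in F$ has $|H_u\cap H_v|\ge\mu$, no colour appears at both ends of a light edge, and every heavy edge has $|S|\ge\mu$.*

*Proof.* Build a multigraph from $G'$ as follows. Identify the ends of each light edge. Join the ends of each heavy edge $uv$ by $\mu$ parallel edges.

For a heavy edge write $h'=k-d'$, and suppose $h'(u)\ge h'(v)$. If $h'(u)-h'(v)<\mu$, also add a new vertex joined to each of $u,v$ by $\nu=\lceil h'(u)/2\rceil+\mu$ edges. In this case $h'(u)\le0.55k+\mu$, so $3\nu\le k$. Since $h'(v)\ge19\mu$, the ends of every heavy edge now have degree at most $k-\mu$.

The identified vertices induce a multigraph with maximum degree at most $0.9k$ and multiplicity at most 4. Colour it by Vizing's theorem. Every other edge has an end $x$ that is an unidentified vertex of $G$. For a neighbour $y$ of such an $x$, the quantity $d(y)+\operatorname{mult}(x,y)$ in the multigraph is at most one of
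$$\Delta+1,\qquad(k-\mu)+\mu,\qquad0.9k+2,\qquad3\nu.$$
All four are at most $k$, so the fan lemma adds the remaining edges one by one.

Restrict the colouring to $G'$. The claims about light edges and common holes are immediate. For a heavy edge, either $h'(u)-h'(v)\ge\mu$, or $|H_u\cup H_v|\ge2\nu\ge|H_u|+2\mu$. In both cases $|S|\ge\mu$. ∎

## 4. Rounds of Kempe changes

A *round* is specified by a matching $\tau$ on $[k]$. For a swap $ab\in\tau$, a *chain* is a component of the spanning subgraph with colours $a,b$. A vertex has an *end* for $ab$ if exactly one of $a,b$ is a hole there. Each chain has zero or two ends.

We will have a set of disjoint edges called *pairs*; initially this set is $F$. If both vertices of a pair have an end for the same swap, we may *tie* these two ends. A pair is *fully tied* if we always do so. It is *half tied* if we do so exactly when the two vertices miss the same colour of the swap.

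A *strand* is a maximal set of chains connected by ties. To *switch* it is to exchange its two colours. Switching any set of strands preserves properness. The following facts are immediate.

**(K1)** A strand has at most two untied ends. The set $H_v$ changes only through ends at $v$.

**(K2)** At a fully tied pair, each swap acts on both $H_u$ and $H_v$ or on neither. The pair has one untied end for $ab$ if $|S\cap\{a,b\}|=1$, and none otherwise. The set $S$ changes only through these ends.

**(K3)** At a half tied pair, the number of common holes in a swap cannot decrease, and $s(u)-s(v)$ changes only through untied ends. The number of untied ends for $ab$ has the parity of $|S\cap\{a,b\}|$.

### Random rounds

Suppose we perform $T=O(\log^5\Delta)$ rounds along a prescribed network, and wish to control a quantity $\Phi$ at the end. A *forecast* for $\Phi$ is a sequence $\Phi_0,\dots,\Phi_T=\Phi$ of nonnegative functions of the colouring with the following property. Given any colouring that can occur before round $t$, switch each strand according to an independent fair coin. Then $\Phi_t$ is a read-$O(1)$ sum of nonnegative terms of size $O(1)$, and $\mathbb E\Phi_t=\Phi_{t-1}\pm O(1)$.

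**Lemma 5.** *Consider a family of forecasts, each of which shares coins with at most $\exp(\log^7\Delta)$ others in each round. The switches can be chosen so that all of them satisfy*
$$\Phi=(1+o(1))\Phi_0\pm L.$$
*Forecasts may start and stop at intermediate rounds, and may be chosen after seeing the colouring at their start.*

*Proof.* In a given round, the inequality
$$|\Phi_t-\Phi_{t-1}|\le\Phi_{t-1}\log^{-6}\Delta+\log^{14}\Delta$$
fails with probability $\exp(-\Omega(\log^8\Delta))$. The Local Lemma gives an outcome satisfying it for all forecasts. Fix that outcome and continue. The accumulated relative error is $O(1/\log\Delta)$, and the accumulated additive error is $O(\log^{19}\Delta)$. ∎

We use two standard kinds of forecast.

**(a)** Let $\Phi=\sum_wf_w(H_w)$, where the $f_w$ are nonnegative and bounded and the vertices $w$ are not tied. Replace each term by its expectation when the current $H_w$ is run through the rest of the network. Different swaps at $w$ use different coins, so $\mathbb E\Phi_t=\Phi_{t-1}$. The sum is read-2 by (K1).

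If all the $w$ are neighbours of one vertex $v$, we may also let $f_w$ depend on $c(vw)$. The sum is then read-4, since a strand contains at most two edges at $v$.

**(b)** Let $\Phi=|R\cap Y|$ for a fixed set $Y$ of colours. Here $R$ is $H_v$ or $[k]\setminus H_v$, or is $H_u\cap H_v$ or $S_{uv}$ for a fully tied pair. Take $\Phi_t=\sum_{a\in R}p_t(a)$, where $p_t(a)$ is the probability that the rest of the network takes $a$ into $Y$. Grouping by swaps gives a read-1 sum.

Each of our forecasts concerns only the ball of radius 2 around some vertex, and there are $\Delta^{O(1)}$ forecasts per vertex. By (K1), the dependency hypothesis of Lemma 5 is therefore automatic when the forecasts depend only on untied ends.

### Deterministic rounds

Consider finitely many two-state *switches* and finitely many *constraints*. Each constraint has some *ports*, and whether it holds depends only on their states. Each port is attached to a switch, and each switch has at most two ports. Toggling a switch toggles its ports.

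**Lemma 6.** *Suppose that:*

1. *no constraint has exactly one port;*
2. *if a constraint fails after toggling at most one of its ports, then it holds after toggling any one or two further ports.*

*Then any failing constraint that has a port can be made to hold, while all constraints that held before still hold.*

*Proof.* Toggle a switch at the failing constraint. If its other port is at an unvisited constraint that now fails, toggle the switch of a different port there. Continue in this way. No switch is used twice.

The process stops at a switch with no other port, at a new constraint that holds, or at a constraint already visited. Every constraint that we left has had one or two further ports toggled since it failed, so it holds. ∎

We also use Lemma 6 for constraints $\sigma\ne0$, where $\sigma$ lies in an abelian group and toggling a port adds a nonzero *effect* to $\sigma$. In this case we first *cancel*: while a constraint has two ports with opposite effects, delete them and merge their switches. A merged switch still has at most two ports. After cancellation, condition 2 holds automatically.

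In our applications, the switches are strands and the ports are untied ends.

## 5. The first shuffle

Start with the colouring of Lemma 4. Use the network of Lemma 2 on $[k]$, of length $T$, with all pairs fully tied. In this section only, some forecasts depend on edge colours or tied ends. To bound their dependencies, we shorten the strands before each round by *cutting* a few edges, that is, by giving them colour $k+1$.

### Cutting

Put $\rho=100T$ and $K=\Delta^{\rho+30}$. We ensure that any two cut edges are at distance more than 20, and that two edges cut in the same round are at distance more than $\rho$.

List the edges of each strand in their natural order, so that consecutive edges are at distance at most 1. Divide the list into segments of $K$ edges and a shorter remainder. Call an edge *eligible* if it is at distance more than 20 from all earlier cuts.

Consider a run of consecutive ineligible edges. Assign to each an earlier cut within distance 20. Consecutively assigned cuts are at distance at most 43. If more than $T$ different cuts were assigned, two of the first $T+1$ would come from the same round and be at distance at most $44T<\rho$. Thus at most $T$ cuts are assigned, and the run has fewer than $\Delta^{22}$ edges.

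Each segment consequently has at least $\Delta^{\rho+8}$ eligible edges, while at most $\Delta^{\rho+2}$ edges lie within distance $\rho$ of a given edge. By Haxell's theorem, we can cut one eligible edge from every segment, with these edges at mutual distances greater than $\rho$.

The strands fall into pieces of at most $3K$ edges, and we switch these pieces in place of the strands. They are the strands of the new colouring, except that we make no tie at an end newly created by a cut. This exception cannot affect a light pair: if a cut creates an end at $u$, then $u$ had both colours of the swap, so its partner has neither. At a heavy pair it affects at most one swap in the entire process.

As the cuts are far apart, they change each forecast by $O(1)$ per round. Also $K=\exp(O(\log^6\Delta))$. Hence Lemma 5 applies.

### The resulting colouring

We obtain the following for every vertex $v$ and colour $a$.

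**(A1)** There are $O(L)$ neighbours $w\in U$ of $v$ of each of these kinds:

- $c(vw)\in Z^+$ and $H_w\subseteq Z^+$;
- $H_w=\{a\}$;
- $|H_w|\ge2$ and $H_w\subseteq Z^+$.

**(A2)** If $v\in U$, then $|H_v\cap Z^+|=O(L)$.

**(A3)** If $v$ is wide, it has $\Omega(\Delta^{0.75})$ holes and $\Omega(\Delta^{0.75})$ non-holes in $C_0$.

**(A4)** Every edge of $F$ has at least $\mu/2$ common holes outside $X_2$. If it contains a wide vertex, then also $|S\setminus X_2|\ge3$.

Indeed, the initial forecasts are within $o(1)$ of their expectations under a uniformly random permutation of $[k]$. For (A1) and (A2) these expectations are $O(1)$. For (A3) use $|C_0|\sim k/17$. For (A4) use Lemma 4 and $|X_2|<k/4$. All the estimates have room for further changes of size $O(1)$.

We make two such changes.

1. If a cut edge has both ends in $U$ and they have a common hole, give it that colour and no longer regard it as cut.
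2. Suppose $uw$ is cut, where $uv\in F$, $d'(u)=1$ and $d'(v)=2$. Recolour $uw$ with a hole of $w$. If $w\in V(F)$, choose a hole shared with its partner.

Let $V_0$ consist of the ends of all cut edges, including those recoloured by rule 2, together with their $F$-partners. Every ball of radius 8 contains at most four vertices of $V_0$.

Two adjacent vertices of $V_0\cap U$ are joined by an edge of colour $k+1$. They have disjoint hole sets of size at least 2, so $|S|\ge4$. We add these edges to the set of pairs and call them *cut pairs*.

Call a pair *active* if $|S|\ge3$ at this moment, and *inactive* otherwise. These labels will not change. All cut pairs, and all pairs containing a wide vertex, are active.

An inactive pair $uv$ is light and has $d'(u)+d'(v)\le3$. As $G$ has no isolated edge, up to symmetry it has one of three forms:

**(I1)** $d'(u)=0<d'(v)$.

**(I2)** $d'(u)=d'(v)=1$, and the two edges have different colours.

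**(I3)** $d'(u)=1$, $d'(v)=2$, both vertices lie in $V_0$, and $v$ sees either colour $k+1$ or the colour at $u$.

*Inactive pairs are fully tied in all later rounds.* By (K2) they keep their form, so they keep $s(u)\ne s(v)$.

## 6. Separating the active pairs modulo 17

Call a hole *mobile* if it lies outside $Z$. Call a vertex of $U$ *stuck* if it has no mobile hole. A *$Q$-edge* is an edge with colour in $Q$.

**Lemma 7.** *Further rounds give a colouring with the following properties.*

**(B1)** *Every vertex is joined to $O(L)$ stuck vertices by $Q$-edges. It has $O(L)$ stuck neighbours with at least two holes, and $O(L)$ stuck neighbours with any prescribed single hole.*

**(B2)** *Every vertex of $U$ has $O(L)$ holes in $Q$.*

**(B3)** *Every wide vertex outside $V_0$ has $\Omega(\Delta^{0.75})$ holes and $\Omega(\Delta^{0.75})$ non-holes in $C_0$.*

**(B4)** *Every edge of $F$ has at least $\mu/2$ common holes in $A\cup B$.*

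**(B5)** *Every active pair $uv$ has $s(u)\not\equiv s(v)\pmod{17}$, and $|S\cap A_i|$ is odd for at least two indices $i$.*

*Proof.* **Step 1: moving two elements of $S$ into $A\cup B$.** Perform a round with $\tau_2$, then one with $\tau_1$. Leave the edges of $F$ containing a wide vertex untied, and fully tie all other pairs. In the round with $\tau_i$, impose two types of constraint.

- Suppose a fully tied active pair has $|S\cap X_i|\ge2$. We require that $S$ meet $X_i\setminus X_{i-1}$ afterwards. This is automatic if $S$ contains both colours of a swap. Otherwise, choose two swaps meeting $S$ and forbid both of these elements of $S$ from finishing in $X_{i-1}$.
- At each wide vertex outside the cut pairs, group its holes in $C_0$ into twos, leaving at most one over. Do the same with its non-holes in $C_0$. If both colours of a group give ends at the vertex, forbid switching both ends.

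Each constraint has two ports and forbids one of their four states. No end is used by two constraints. Repeated use of Lemma 6 therefore satisfies them all.

The second type of constraint gives (B3). Colours move only within components of $\tau_1\cup\tau_2$, so (A1) and (A2) give (B1) and (B2). Colours outside $X_2$ are untouched, so (A4) gives (B4).

Every active pair now has $|S\cap(A\cup B)|\ge2$. For untied pairs this follows from (A4). For a tied pair, the first round leaves an element of $S$ outside $X_1$. Then either two elements are outside $X_1$, or the second round leaves another in $X_1\setminus X_0$.

Every active pair also has $|(A\cup B)\setminus S|\ge3$. For edges of $F$ use (B4), and for cut pairs use $|S|=o(k)$.

The remaining steps use only colours in $A\cup B$, with all pairs fully or half tied. They therefore preserve (B1)–(B4).

**Step 2: splitting $S$ between $A$ and $B$.** Fully tie all pairs, and use a perfect matching between $A$ and $B$. For an active pair with at least three untied ends, forbid the corresponding elements of $S$ from all finishing on the same side. The two forbidden states differ in at least three ports, so Lemma 6 satisfies all these constraints.

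For such a pair, $S\cap A$ and $S\cap B$ are now nonempty proper subsets of $A$ and $B$. The same is true for an active pair with at most two untied ends and $|S\cap(A\cup B)|\ge3$: some swap lies inside $S$, and some swap is disjoint from $S$. The only remaining case is $|S\cap(A\cup B)|=2$.

In every case, either $S$ meets both $A$ and $B$ in odd size, or it meets one of them in a nonempty proper subset of even size.

**Step 3: obtaining two odd intersections.** Keep all pairs fully tied. Consider the active pairs for which $S\cap A$ is a nonempty proper subset of even size. For each, impose the constraint
$$\sigma=(|S\cap A_i|\bmod2)_{i=1}^4\ne0\quad\text{in }\mathbb F_2^4.$$

Use any perfect matching on $A$ whose swaps join different parts $A_i$. A swap between $A_i$ and $A_j$ has the nonzero effect $e_i+e_j$. Each constraint has an even number of ports, both before and after cancellation. Hence Lemma 6 can repair a failing constraint, provided one of its ports survives cancellation.

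We choose the matching to ensure this. For the failing pair, there are colours $a\in S$ and $a'\notin S$ in different parts $A_i,A_j$ of $A$. Take $b,b'$ from the other two parts, one from each. Consider two perfect matchings of the above kind that agree except that one contains $aa',bb'$ and the other contains $ab,a'b'$. The numbers of ports with effect $e_i+e_j$ at the failing pair differ by exactly one. For one of the matchings this number is odd, so a port survives.

Repeat until all constraints hold, and then do the same in $B$. A nonzero vector of even weight has at least two nonzero coordinates. Together with Step 2, this shows that every active pair has at least two odd intersections $S\cap A_i$.

**Step 4: the congruence.** Half tie the active pairs. On $A\cup B$, use the swaps $\{17j+i,17j+17-i\}$ with $1\le i\le8$. These preserve the parities of all $|S\cap A_i|$. For each active pair, impose $s(u)-s(v)\ne0$ in $\mathbb Z_{17}$.

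A port in $A_i$ has effect $\pm2i$. Ports in different parts cannot cancel. By (K3) and Step 3, every constraint retains at least two ports after cancellation. Lemma 6 now repairs the failing constraints one at a time. ∎

## 7. The second shuffle

The colours in $Z$ now stay fixed until Section 8. We perform three phases of rounds, in which cut pairs are not tied.

1. Use the networks of Lemma 2 on $C_1,\dots,C_{16}$, with all edges of $F$ fully tied.
2. Use the network of Lemma 2 on $C_0$, with the active pairs untied.
3. Half tie the active edges of $F$. Write the colours of each block outside $Z$ as $\beta+17x+i$, where $\beta$ depends on the block, $0\le x<2^J$ and $1\le i\le17$. In round $j=0,\dots,J-1$, match colours with the same $\beta,i$ whose values of $x$ differ exactly in binary digit $j$.

Every swap lies within a class $C_i$. Together with (K2) and (K3), this shows that (B1)–(B5) are preserved.

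Write $s^-$ for the sums after phase 2, and $s$ for those after phase 3. Put $U_1=U\setminus V_0$. Since phase 3 acts within blocks,
$$|s(v)-s^-(v)|\le k\ell\ \text{ for all }v,\qquad |s(v)-s^-(v)|\le\Delta^{0.97}\ \text{ for }v\in U_1.\tag{2}$$

Recolouring a $Q$-edge $e$ with $k+1$ adds $g(e)=k+1-c(e)$ to the sums at its ends. Put $\Gamma=\{k+1-c:c\in Q\}$. Call an active edge $uv\in F$ *dangerous* if
$$s(u)-s(v)=g-g'\quad\text{for some }g,g'\in\Gamma\cup\{0\}.$$

Call $u\in U_1$ *extreme* if, after phase 3, it has exactly one mobile hole $a$, and $a\le2\sqrt k$ or $a\ge k-2\sqrt k$. For such $u$ and $c\in Q$, put $\omega_u(c)=4$ if $a,c$ are at the same end of $[k]$, and $\omega_u(c)=2$ otherwise. For all other vertices put $\omega_u(c)=3$. In every case $\sum_{c\in Q}\omega_u(c)=3q$.

**Lemma 8.** *The switches can be chosen so that the following hold for every vertex $v$ and all integers $t,t'$.*

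**(R1)** *At most $O(L)$ neighbours $u\in U_1$ of $v$ have $s(u)=t$.*

**(R2)** *For each $\delta\in\{-1,0,1\}$, at most $O(L)$ $Q$-edges $vw$ with $w\in U_1$ satisfy $|s^-(w)+\delta g(vw)-t|\le\Delta^{0.97}$. In particular, $O(L)$ satisfy $s(w)+\delta g(vw)=t$.*

**(R3)** *At most $O(L)$ $Q$-edges join $v$ to extreme vertices or to dangerous pairs.*

**(R4)** *We have $\sum\omega_u(c)\le(2+o(1))q$, summing over $u\in N(v)\cap U_1$ and $c\in Q$ with $s(u)+k+1-c=t$.*

**(R5)** *At most $O(qm^{-1/4})$ $Q$-edges $ux$, with $u\in N(v)\cap U_1$ and $x\in U_1$, satisfy $s(u)+g(ux)=t$ and $s(x)+g(ux)=t'$.*

**(R6)** *At most $\Delta^{0.7}$ wide neighbours $x\notin V_0$ of $v$ satisfy $|s^-(x)-t|\le3k\ell$.*

*Proof.* Only polynomially many $t,t'$ matter, and all forecasts below depend only on untied ends. By Lemma 5 it suffices to bound their initial values. Unless stated otherwise, they are of type (a) and start with phase 1.

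Run the hole set of a non-stuck $u\in U_1$ through the network. After phase 2, and also after phase 3, its holes in the classes $C_i$ are independent uniformly random subsets of the given sizes, up to total variation error $O(k^{-20})$. We compute with this law. Label the holes randomly within each class. Conditional on the others, any one mobile hole is uniform on $(1-o(1))k/17$ colours of its class. In particular, each value of $s(u)$ or $s^-(u)$ has probability $O(1/k)$.

**(R1) and (R2).** The non-stuck vertices give initial forecasts $O(1)$ and $O(q\Delta^{-0.03})=o(1)$, respectively. The stuck vertices are covered by (B1).

**(R3).** The initial forecast for extreme vertices is $O(q/\sqrt k)=o(1)$.

For dangerous pairs, start at phase 3. Let $\sigma$ be the difference of the sums at an active edge of $F$. In round $j$, each untied end changes $\sigma$ by $\pm17\cdot2^j$ when switched. By (B5) and (K3), some swap has exactly one untied end at this pair. Thus $\sigma\bmod2^j$ is unchanged, and the next binary digit of $\sigma$ becomes uniformly random.

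It follows that
$$2^{j-J}\,\mathbf1[\sigma\equiv z\pmod{2^j}],$$
evaluated before round $j$, is a forecast for the event $\sigma\equiv z\pmod{2^J}$. Sum this over the at most $(q+1)^2$ residues of dangerous values, and then over the at most $q$ pairs joined to $v$ by $Q$-edges. Each pair contributes a term in $[0,1]$, and the sum is read-2. Its initial value is at most $q(q+1)^22^{-J}=O(1)$.

**(R4).** By (1) and (B1),
$$O(mL)\text{ stuck neighbours }u\in U_1\text{ of }v\text{ have }t-s(u)\in\Gamma.\tag{3}$$
These contribute $o(q)$.

For a non-stuck $u$, condition on all holes except one mobile hole $a$. The equation $s(u)+k+1-c=t$ becomes $a+c=z$ for a fixed $z$. Each half of $Q$ has $q/34$ colours of the required residue, so it supplies a solution with probability at most $(1+o(1))q/(2k)$.

If only one half can supply a solution, the expected contribution of $u$ is at most $(2+o(1))q/k$, since $\omega_u\le4$. If both halves can, then $|z-k|\le\sqrt k$. There are two cases.

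- If $a$ is the only mobile hole, every solution makes $u$ extreme with $\omega_u(c)=2$. The expected contribution is again at most $(2+o(1))q/k$.
- If there is another mobile hole, the event $|z-k|\le\sqrt k$ has probability $O(k^{-1/2})$ and contributes $o(q/k)$.

Summing over the neighbours proves (R4).

**(R5).** Each $u$ contributes at most one edge, and only if $t-s(u)\in\Gamma$. Stuck vertices are covered by (3).

Suppose $u$ has more than $\sqrt m$ mobile holes. Conditional on all but one, the event $t-s(u)\in\Gamma$ has probability $O(q/k)$. It is impossible unless the sum of the other holes lies in a fixed interval of length $2k$. Some class contains $\Omega(\sqrt m)$, and only $o(k)$, of these other holes, so Lemma 3 bounds the probability of this by $O(m^{-1/4})$. These vertices therefore contribute $O(qm^{-1/4})$.

Now suppose $u$ has between 1 and $\sqrt m$ mobile holes. As a function of $H_u$ after phase 2, define
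$$f_u=\max_{g\in\Gamma}\Pr(\text{running phase 3 gives }s(u)=t-g).$$
This vanishes unless $s^-(u)$ is within $\sqrt m\,\ell$ of $t-\Gamma$. That condition confines $s^-(u)$ to a union of $2m$ intervals, each of length $O(\sqrt m\,\ell)$.

If some mobile hole is alone in its block, the binary-digit argument from (R3) gives $f_u\le2^{-J}=17/\ell$. Otherwise, the first mobile hole shares a block with another. Given the label of that other hole and the values of the rest, there are $O(m^{3/2}\ell^2)$ choices for the two holes with $f_u\ne0$. Hence
$$\mathbb Ef_u=O\Big(\frac{m^{3/2}\ell}{k}\cdot\frac1\ell\Big)+O\Big(\frac{m^2\ell^2}{k^2}\Big)=O(m^{3/2}/k).$$
We can thus arrange that $\sum_uf_u=O(m^{3/2})$ after phase 2.

At that time, (R2) and (2) leave only $O(L)$ edges $ux$ at each $u$ for which $s(x)+g(ux)=t'$ is still possible. Start a new forecast counting the $u$ for which $s(u)+g(ux)=t$ on one of these edges. Its initial value is $O(Lm^{3/2})=o(qm^{-1/4})$.

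**(R6).** Start at phase 2, during which wide vertices are untied. By (B3) and Lemma 3, the initial forecast is $O(\Delta\cdot\ell\Delta^{-0.375})=\Delta^{0.625+o(1)}$. ∎

## 8. The matching of the last colour

Throughout this section, $s$ denotes the sums in the colouring given by Lemma 8.

**Lemma 9.** *There is a matching $M$ of $Q$-edges, avoiding $V_0$, whose recolouring with $k+1$ gives different sums to the ends of every edge of $G[U]$ and every edge of $F$.*

### 8.1 Moves and resources

Take the $Q$-edges with at least one end in $U_1$. Delete an edge $e=uw$ in any of these cases:

**(D1)** It meets $V_0$ or a dangerous pair.

**(D2)** Both ends lie in $U_1$ and $s(u)-s(w)\in\{0,\pm g(e)\}$.

**(D3)** An end $u\in U_1$ has a neighbour $z\in V_0$ with $s(u)+g(e)=s(z)$.

By (R2), (R3) and the sparsity of $V_0$, each vertex of $U_1$ loses $O(L)$ edges.

Replace each remaining edge $uw$ of colour $c$ by $\omega_u(c)\omega_w(c)$ parallel copies. Identify the two vertices of each inactive pair of form (I2). Call the resulting multigraph $G_1$, and call its edges *moves*.

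Recolouring any matching of $G_1$ keeps the ends of every edge of $F$ distinguished. Dangerous pairs are untouched and satisfy (B5). Other active pairs are safe by the definition of dangerous. Inactive pairs are safe by (I1)–(I3), the identification, and (D1). It remains to deal with $G[U]$.

A *resource* is either a vertex of $G_1$ or a *slot* $(u,t)$, where $u\in U_1$ and $t\in s(u)+\Gamma$.

- A move $e$ *uses* its ends, and the slot $(u,s(u)+g(e))$ for each end $u\in U_1$.
- It *blocks* its ends, and every slot $(v,t)$ for which it uses a slot $(u,t)$ with $u\in N_G(v)$.

Two distinct moves *conflict* if one blocks a resource used by the other. In that case the second also blocks a resource used by the first.

Let $\mathcal B_r$ be the set of moves blocking $r$, and put $D=9q$. By (B2) and (R3),
$$|\mathcal B_v|=D\pm O(L)\ \text{ for }v\in U_1,\qquad |\mathcal B_v|\le D+O(L)\ \text{ for all vertices }v.\tag{4}$$
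By (R4) and $\omega\le4$,
$$|\mathcal B_r|\le(8/9+o(1))D\quad\text{for every slot }r.\tag{5}$$

The *label* of a vertex is the vertex itself, and the label of $(u,t)$ is $t$. A move *carries* the labels of the resources it uses. These are at most four in number, and are distinct by (D2). A move blocks only resources whose labels it carries. From (R2) and (R5) we obtain:

**(C)** If $\lambda$ is not the label of $r$, then $O(qm^{-1/4})$ moves in $\mathcal B_r$ carry $\lambda$. If $r$ or $\lambda$ is a vertex, the bound is $O(L)$.

For $e\in\mathcal B_r$, let $R_r(e)$ be the set of resources used by $e$, omitting the one with the same label as $r$. Let $N_r$ be the set of ends in $U_1\setminus\{r\}$ of moves in $\mathcal B_r$. Then $|N_r|\le3D$.

### 8.2 The nibble

Put
$$\eta=L^{-3},\qquad\varepsilon=L^{-5},\qquad\theta=L^{-16},\qquad I=\lfloor(1-\eta-\varepsilon)/\theta\rfloor.$$
Initially all resources are alive. In steps $i=0,\dots,I$ we kill some of them, and in step 0 we also choose a vertex set $W_0$. Define
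$$y_r(i)=\begin{cases}1-\eta-i\theta&\text{if }r\text{ is a vertex},\\0.99-0.9i\theta&\text{if }r\text{ is a slot}.\end{cases}$$
These numbers are always at least $\varepsilon$, and at least $0.09$ for slots. For vertices, $y_r(I)\le2\varepsilon$.

After step $i$, let $\xi_r=\mathbf1[r\text{ is alive}]/y_r(i)$. For every resource $r$ and every $v\in U_1$, we track
$$\Psi_r=\frac1D\sum_{e\in\mathcal B_r}\prod_{r'\in R_r(e)}\xi_{r'},\qquad
\Psi'_r=\frac1D\sum_{x\in N_r}\xi_x,$$
$$\Psi''_v=\frac1D\sum_{\substack{\text{moves }e=vw\\w\in W_0}}\ \prod_{\text{slots }r'\text{ used by }e}\xi_{r'}.$$
Their respective *targets* are $|\mathcal B_r|/D$, $|N_r|/D$ and $\eta|\mathcal B_v|/D$. We ensure that after step $i$ each sum is within $(i+1)m^{-1/10}=o(\theta)$ of its target.

Each elementary random choice below affects resources of at most four labels. By (C), each tracked sum is therefore read-$O(qm^{-1/4})$, with terms at most $\varepsilon^{-3}/D$ and mean $O(1)$. It deviates from its mean by more than $m^{-1/10}/2$ with probability at most $\exp(-m^{1/20-o(1)})$.

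All other bad events below have probability at most $e^{-L}$. Every event is determined within bounded distance in $G$, and there are $\Delta^{O(1)}$ events per vertex. Thus in each step the Local Lemma gives an outcome avoiding all bad events.

**Step 0.** Put each vertex of $G_1$ in $W_0$ independently with probability $\eta$, and kill the vertices of $W_0$. Kill a slot $(v,t)$ if $v$ has a neighbour $w\in W_0\cap U_1$ with $s(w)=t$. By (R1), this has probability $O(L\eta)=o(1)$. Use an additional independent coin at each slot to make its probability of dying exactly $0.01$.

By (D2), the resources used by a given move survive independently. The tracked sums therefore have their targets as means.

Obtain $W$ from $W_0$ by removing each $w\in U_1$ that has a neighbour $x\in(W_0\cap U_1)\cup V_0$ with $s(x)=s(w)$. By (R1), the number removed from $N_r$ is a read-$O(L)$ sum with mean $O(L\eta^2D+L)$. We may thus require
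$$|N_r\cap(W_0\setminus W)|=O(\varepsilon D).\tag{6}$$

**Step $i\ge1$.** Using the values from the previous step, select each move $e$ independently with probability
$$p_e=\frac{(1-\theta)\theta}{D}\prod_{r\text{ used by }e}\xi_r.$$
Kill every resource blocked by a selected move. *Keep* the selected moves that conflict with no other selected move.

Put $P_r=\sum_{e\in\mathcal B_r}p_e$ and $\alpha_r=1-y_r(i)/y_r(i-1)$. We have
$$P_r\le(1-\theta)\theta\,\Psi_r/y_r(i-1),$$
with equality when $r$ is a living vertex. By (4) and (5), it follows that $P_r\le\alpha_r\le\theta/\varepsilon$. Use an additional independent coin to make each living resource die with probability exactly $\alpha_r$.

For a living $v\in U_1$, we have $P_v\ge(1-2\theta)\alpha_v$, and $v$ is blocked with probability at least $P_v-P_v^2$. Its additional coin therefore kills it with probability $O(\theta^2/\varepsilon^2)$.

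Take any set of living resources used by one move. By (C), only $O(qm^{-1/4})$ moves block two of them. Their joint survival probability is consequently the product of their individual survival probabilities, multiplied by
$$1+O(qm^{-1/4}\max_ep_e)=1+O(m^{-1/5}).$$
So the mean of each tracked sum changes by $O(m^{-1/5})$. This maintains the required bounds on the tracked sums.

**Wasted vertices.** Call a vertex of $U_1$ *wasted* in this step if it dies without being covered by a kept move. We claim that we can also ensure
$$\text{at most }O(L\theta^2\varepsilon^{-2}D)\text{ vertices of each }N_r\text{ are wasted in this step}.\tag{7}$$
For deaths caused by the additional coins, this follows from the Chernoff bound.

For the other deaths, first require that each resource be blocked by at most $L$ selected moves. This fails with probability at most $(\theta/\varepsilon)^L$. Each selected move then conflicts with at most $4L$ others.

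Consider the sets $\{e,e'\}$ of two conflicting moves, at least one of which meets $N_r$. They satisfy
$$\sum p_ep_{e'}\le3D\cdot\frac\theta\varepsilon\cdot\frac{4\theta}\varepsilon=:\Lambda.$$
For $j=\lceil6\Lambda\rceil$, the probability that $j$ disjoint such sets are entirely selected is at most $\Lambda^j/j!\le2^{-j}$. Exclude this event, and take a maximal disjoint family of entirely selected sets. Every selected move that meets $N_r$ and is not kept either belongs to a set in this family or conflicts with a move that does. There are at most $2j(4L+1)$ such moves, proving (7).

### 8.3 Covering the remaining vertices

No two kept moves conflict, since a selected move uses only living resources. Let $U^*$ be the set of vertices of $U_1\setminus W$ not covered by kept moves.

Each vertex of $U^*$ lies in $W_0\setminus W$, was wasted, or is still alive. By (6), (7) and the bound on $\Psi'_r$,
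$$|U^*\cap N_r|=O(\varepsilon D+L\theta\varepsilon^{-2}D)=O(\varepsilon D).\tag{8}$$

A *candidate* for $v\in U^*$ is a move $vw$ with $w\in W$ all of whose used slots are alive. Since $\Psi''_v\ge\eta/2$ and $\xi_r\le1/0.09$ for slots, there are $\Omega(\eta D)$ such moves with $w\in W_0$. By (6), each $v\in U^*$ therefore has $\Omega(\eta D)$ candidates.

A candidate conflicts with no kept move, as its ends are uncovered and its slots are alive. If a candidate for another vertex conflicts with $vw$, it blocks $w$ or a slot used by $vw$. By (8) and (C), there are only $O(L\varepsilon D)=o(\eta D)$ such candidates.

Haxell's theorem gives one candidate for each $v\in U^*$, with no two conflicting. Together with the kept moves, they form a matching $M$ covering $U_1\setminus W$.

Recolour $M$ with $k+1$, and consider an edge $ux$ of $G[U]$.

- If both ends are covered, their new sums differ, either because their moves do not conflict or, if they share a move, by (D2).
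- If only $u$ is covered, then $x\in W\cup V_0$. For $x\in W$, the slot $(u,s(x))$, if it exists, died in step 0. For $x\in V_0$, use (D3).
- If neither end is covered, both lie in $W\cup V_0$. Their sums differ by the definition of $W$, unless both lie in $V_0$. In that case they form a cut pair and (B5) applies.

This proves Lemma 9. ∎

## 9. Proof of Theorem 1

Apply Lemma 9. The resulting colouring of $G-F$ is proper, because $M$ avoids the ends of all earlier edges of colour $k+1$.

First consider an edge $ux$ with no end in $V(F)$. If both ends lie in $U$, their sums differ by Lemma 9. Otherwise, say $h(x)>\Delta^{0.96}$. The maximality of $F$ gives $h(u)<\Delta^{0.9}$. The colours of $[k+1]$ missing at $x$ then have sum at least $\Delta^{1.92}/2$, while those missing at $u$ have sum $O(\Delta^{1.9})$. So the sums at $u$ and $x$ differ.

Now colour the edges of $F$ one at a time. Call a vertex *finished* if all its edges are coloured. For $uv\in F$, we choose a common hole that makes the sums at $u$ and $v$ differ from those at their finished neighbours. The sums at $u$ and $v$ already differ, and both increase by the same amount.

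Each finished neighbour of $u$ forbids at most one colour. We claim that these neighbours forbid at most $\Delta^{0.88}$ colours in total. This is clear if $d(u)\le\Delta^{0.88}$.

Otherwise, suppose that a finished neighbour $x$ would have the same sum as $u$. This sum is at least $\Delta^{1.76}/2$. Since $h(u)\ge\Delta^{0.9}$, the corresponding sum of missing colours is at least $\Delta^{1.8}/2$. These two bounds force $x$ to be wide. Also, by (2),
$$|s^-(x)-s^-(u)|\le2(k\ell+2k)\le3k\ell.$$
By (R6) and the sparsity of $V_0$, there are at most $\Delta^{0.7}+4$ such neighbours. This proves the claim.

The same bound holds at $v$. By (B4), there are at least $\mu/2>2\Delta^{0.88}$ common holes, so a suitable colour exists.

After all edges of $F$ are coloured, we have a proper edge colouring of $G$ from $[k+1]=[\Delta+2]$ in which adjacent vertices have different sums. ∎
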